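\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem}
\usepackage[letterpaper,margin=.9in]{geometry}
\usepackage[hidelinks,hypertexnames=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\renewcommand*{\thesection}{\ifnum\value{part}>0 \thepart.\fi\arabic{section}}
\newcommand{\paperpart}[1]{\refstepcounter{part}\setcounter{section}{0}\section*{Part \thepart.\ #1}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\operatorname{id}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\dist}{\operatorname{dist}}
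\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tL}{\widetilde L}

\title{Real-analytic actions of Kazhdan lattices\\preserving an ergodic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a connected semisimple linear Lie group. If $\Gamma$ has property~(T), we show that every ergodic invariant probability of a real-analytic $\Gamma$-action on a compact manifold is homogeneous. It is the image of Haar probability under an equivariant analytic immersion, defined on an open set of full measure in an affine action on double quotients. For a volume, the immersion is a conjugacy onto an open dense set. If $\Gamma$ lacks property~(T), the statement fails already for a volume. This extends a theorem of Rodriguez Hertz and Wang from higher rank to its exact range, which includes all lattices in $\Sp(n,1)$, $n\ge2$, and in $F_4^{-20}$. The main difficulty in rank one is to integrate a local Lie group action. We show that the obstruction is a H\"older function of exponent greater than one, and hence vanishes. The exponent comes from Kostant's gap in the complementary series.
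\end{abstract}

\section{The homogeneous model}\label{sec:model}
Let $G$ be a connected semisimple real linear Lie group and $\Gamma<G$ a lattice, uniform or not. The lattice has Kazhdan's property~(T) exactly when each noncompact simple factor of $G$ either has real rank at least two or is locally isomorphic to $\Sp(n,1)$, $n\ge2$, or to $F_4^{-20}$. Manifolds and actions on them are real-analytic, and $M$ always denotes a compact manifold without boundary.

We use the models of~\cite{RW}. Take a Lie group $L$, a lattice $\Delta<L$ and a compact subgroup $H<L$ for which $C=\Delta\backslash L/H$ is connected. Haar probability on $\Delta\backslash L$ projects to a probability $m_C$. A map of $C$ is \emph{affine} if it is given by
\[
 \Delta gH\longmapsto\Delta b\,\alpha(g)H,\qquad
 \alpha\in\operatorname{Aut}(L),\quad \alpha(H)=H,\quad b\,\alpha(\Delta)b^{-1}=\Delta .
\]
Suppose that a subgroup $\Gamma_C<\Gamma$ of finite index acts on $C$ by affine maps. The induced $\Gamma$-space $Y=\Gamma\times_{\Gamma_C}C$ is a finite union of copies of $C$. Let $\nu$ be the average of the corresponding copies of $m_C$. We call $(Y,\nu)$ a \emph{homogeneous model}. Its smooth locus is the set of points near which the quotient is an analytic manifold.

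\begin{theorem}\label{main}
Suppose that $\Gamma$ has property~(T) and acts on $M$, and let $\mu$ be an ergodic invariant Borel probability. There are a homogeneous model $(Y,\nu)$, an invariant open subset $Y^\circ$ of its smooth locus, and an analytic immersion $i:Y^\circ\to M$, injective on a set of full measure, such that
\[
 \nu(Y^\circ)=1,\qquad i_*(\nu|_{Y^\circ})=\mu,\qquad
 i(\gamma y)=\gamma i(y)\quad(\gamma\in\Gamma,\ y\in Y^\circ).
\]
If $\mu$ is absolutely continuous, then $i$ is an analytic diffeomorphism onto an open set. This set is dense when $\mu$ has full support.
\end{theorem}

The hypothesis on $\Gamma$ cannot be weakened for any lattice.

\begin{theorem}\label{converse}
If $\Gamma$ does not have property~(T), it has an action on a compact manifold, preserving an ergodic analytic volume, for which the conclusion of Theorem~\ref{main} is false.
\end{theorem}

\paragraph{Introduction.}
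Zimmer asked whether the ergodic volume-preserving actions of higher-rank lattices are all built from algebraic ones~\cite{ZimmerICM}. After the blow-ups of Katok and Lewis~\cite{KL}, a conjugacy can be expected only on an open set. Rodriguez Hertz and Wang~\cite{RW} obtained such a conjugacy for analytic actions. They proved Theorem~\ref{main} when $\mu$ is a smooth positive volume and every noncompact simple factor of $G$ has real rank at least two. They also announce there a longer version that treats all invariant probabilities under the same rank hypothesis. For those groups Theorem~\ref{main} is therefore theirs. What is new here is every case with a factor of rank one, together with the converse.

In rank one, Corlette's superrigidity theorem~\cite{Corlette} was extended to cocycles by Corlette and Zimmer~\cite{CZ} and by Fisher and Hitchman~\cite{FH}. These results determine the derivative cocycle of an action up to a measurable change of frame. Lee and Miller~\cite{LM} recently proved that a smooth measure-preserving action of a Kazhdan group on a closed connected manifold is isometric if it preserves a measurable metric. This settles the actions of lattices in $\Sp(n,1)$ and $F_4^{-20}$ with an invariant volume in dimensions below $4n+4$ and $26$. Theorem~\ref{main} has no restriction on the dimension or on the Lyapunov exponents. It does not address $C^\infty$ actions, since Parts~\ref{germs} and~\ref{local} depend on analyticity.

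The rank hypothesis enters~\cite{RW} three times. It is assumed in the theorem on linearizing germs, which is quoted from~\cite{RWgerm}. It gives an ergodic element of the split torus that fixes a coarse Lyapunov space. Finally, it gives an element that contracts or fixes any two weight vectors, and this is how the local flows are shown to generate a Lie group. The last use is the most serious. A Veech group~\cite{Veech} can be a lattice in $\mathrm{SL}(2,\R)$ acting on a punctured surface of higher genus. That action is locally affine, but the local translations do not integrate to an action of $\R^2$. In rank one such branching has to be excluded by a different argument.

We keep the three stages of~\cite{RW}. We also take from that paper the constancy of a change of chart on an ergodic joining, the uniform bounds for such changes, and the passage from a measured action to the model. The plan of Part~\ref{germs}, with one spherical average for all degrees and a normalization of the invariant coefficients, is that of~\cite{RWgerm}. We prove the convergence in full because the theorem there is stated only in higher rank. Part~\ref{local} uses Ratner's polynomial divergence argument~\cite{Ratner}, in the form with an invariant complement presented by Einsiedler~\cite{Einsiedler}. We have not seen the longer version of~\cite{RW}, and Part~\ref{local} may overlap with it. The escape estimate in Part~\ref{global} is of the kind used to bound the dimension of sets of nondense orbits, as in~\cite{KM}. Its application to the integration problem is the main new step.

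\paragraph{Outline of the proof.}
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item \textbf{Linearizing germs.}
After passage to finite index we have a lattice $\Lambda$ in a group $G_0$ without compact factors. Theorem~\ref{thm:germs} gives a representation $\rho:G_0\to\GL(V)$ and a probability $\eta$ on the analytic chart germs $\psi:(V,0)\to M$ that is invariant under $\psi\mapsto\gamma\psi\rho(\gamma)^{-1}$. Cocycle superrigidity provides formal charts, and the spectral gap makes them converge.

\item \textbf{Local homogeneity.}
The vector fields near $0\in V$ whose flows preserve $\eta$ by composition on the right form a finite-dimensional Lie algebra $\fl$. Suppose that all its orbits were null. A unipotent flow would then separate two nearby generic charts in a transverse direction, and this would produce a vector field outside $\fl$ that preserves $\eta$. So $\eta$ is a smooth measure on a manifold locally modeled on a Lie group $\tL$ (Proposition~\ref{prop:leaf}).

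\item \textbf{Integration.}
A split element $a$ factors each small $l\in\tL$ as $l^+l^0l^-$. By recurrence each factor acts almost everywhere, which defines a transformation $F(l)$. Conjugate $a$ by an element of size $\epsilon$ in a short root direction of a rank-one factor. Then $F(l)$ changes only at points whose orbit stays near the edge of the manifold for time $\log(1/\epsilon)$. Kostant's theorem bounds their measure by $C\epsilon^{3/2}$. Since $3/2>1$, the transformation does not change at all, and the group law follows (Theorem~\ref{thm:integration}).
\end{enumerate}
Part~\ref{sharp} proves Theorem~\ref{converse}.

\paperpart{The lattice and its linearizing germs}\label{germs}
\noindent\textbf{Outline of Part I.}
We remove the compact factors and state the results that we quote. Lemma~\ref{lem:formal} gives equivariant jets of charts of every order. Lemma~\ref{lem:linear} estimates the solutions of the cohomological equation with a constant that is independent of the representation. An iteration that doubles the order then gives convergence.

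\section{Reduction and quoted results}\label{sec:reduction}
Property~(T) is assumed until Part~\ref{sharp}. If $\Gamma$ is finite or $\dim M=0$, then $\mu$ is carried by a finite orbit and we take $C$ to be a point. We exclude these cases.

The following reduction is that of~\cite[\S I.1]{RW}. The group $G$ has a finite cover $G_0\times C_0$, where $C_0$ is compact and $G_0$ is the group of real points of a simply connected semisimple algebraic group without compact factors. By Selberg's lemma the preimage of $\Gamma$ has a torsion-free normal subgroup of finite index. This subgroup maps isomorphically onto a subgroup $\Lambda\lhd\Gamma$ and onto a lattice in $G_0$, and we identify the two. Conjugation of $\Lambda$ by $t\in\Gamma$ is conjugation by some $g_t\in G_0$. The measure $\mu$ is the average of the finitely many distinct $\Gamma$-translates of one $\Lambda$-ergodic probability $\mu_1$.

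Fix a maximal compact subgroup $K_0<G_0$, the Cartan decomposition $\fk_0\oplus\fp$, and a maximal abelian subspace $\fa=\bigoplus\fa_i$ of $\fp$, with one summand for each simple factor. For a factor of rank one, the restricted roots are written $\pm\alpha_i,\pm2\alpha_i$. A \emph{module} is a finite-dimensional real representation of $G_0$. Every module has an \emph{admissible} inner product, for which $\fk_0$ acts by skew operators and $\fp$ by symmetric ones. The \emph{suspension} of an ergodic probability-preserving $\Lambda$-space $P$ is the ergodic $G_0$-space $(G_0\times P)/\Lambda$, where $[g,p]=[g\gamma^{-1},\gamma p]$. Its probability is always denoted by $m$.

We use two classical facts that hold in every rank.
\begin{description}[leftmargin=1.5em,font=\normalfont\itshape]
\item[Borel density.] A $\Lambda$-invariant probability on a module, or on one of its Grassmannians, is carried by the $G_0$-fixed points; see~\cite[\S I.3]{RW}. Hence an equivariant measurable map from an ergodic probability space to either target is constant and $G_0$-fixed. Also, $\Lambda$-invariant subspaces are submodules, and vectors with bounded $\Lambda$-orbit are fixed.
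\item[Moore's theorem.] Let $G_0$ act ergodically, preserving a probability. Then every lattice is ergodic. So is every split or unipotent one-parameter subgroup that projects nontrivially to all simple factors; see~\cite[Chapter~2]{ZimmerBook}.
\end{description}

\begin{lemma}[Uniform decay]\label{lem:decay}
There are $C,c>0$ with the following property. Let $\pi$ be a unitary representation of $G_0$ without invariant vectors, and let $\Pi$ be the projection onto its $K_0$-fixed vectors. For $A=\sum A_i\in\fa$,
\[
 \|\Pi\,\pi(\exp A)\,\Pi\|\le C\max_i e^{-\kappa_i},\qquad
 \kappa_i=\begin{cases}\frac74|\alpha_i(A_i)|&\text{if }\dim\fa_i=1,\\ c\,|A_i|&\text{if }\dim\fa_i\ge2.\end{cases}
\]
\end{lemma}
\begin{proof}
The representation is a direct sum of subrepresentations, in each of which some simple factor has no invariant vector. The operator is a product of contractions, one for each factor. So we may assume that $G_0$ is simple. The norm is then at most the supremum of $|\varphi(\exp A)|$ over the nonconstant positive definite spherical functions $\varphi$. In higher rank this supremum decays exponentially, by Cowling~\cite{Cowling}. In rank one let $s_0\alpha$ be half the sum of the positive roots and put $t=|\alpha(A)|$. The spherical function of parameter $s$ satisfies
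\[
 |\varphi_s(\exp A)|\le C(1+t)\,e^{(|\operatorname{Re}s|-s_0)t}.
\]
Kostant~\cite{Kostant} showed that a nonconstant positive definite $\varphi_s$ has $|\operatorname{Re}s|\le 2n-1$ for $\Sp(n,1)$, $n\ge2$, where $s_0=2n+1$. For $F_4^{-20}$ it has $|\operatorname{Re}s|\le5$, where $s_0=11$. In both cases the difference is at least $2$.
\end{proof}

A cocycle $\beta$ with values in $\GL(n,\R)$ is \emph{square integrable} if $\log^+\|\beta(\gamma,\cdot)^{\pm1}\|\in L^2$ for each $\gamma$. The theorem of Fisher and Hitchman~\cite{FH} is used in the following form.
\begin{quote}\itshape
Let a cocompact lattice in $G_0$ act ergodically, preserving a probability. Every square integrable cocycle into $\GL(n,\R)$ is measurably cohomologous to $\rho(\gamma)\kappa(\gamma,x)$. Here $\rho$ is a representation of $G_0$, and $\kappa$ takes values in a compact group centralizing $\rho(G_0)$.
\end{quote}
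The consequence that we need also holds for nonuniform lattices.

\begin{proposition}[Constant frames]\label{prop:frames}
Let $E$ be a measurable vector bundle over an ergodic probability-preserving $\Lambda$-space $P$, with a square integrable linear action of $\Lambda$. There are a module $V$ and an ergodic extension $P'\to P$ over which $E$ is equivariantly isomorphic to $P'\times V$.
\end{proposition}
\begin{proof}
Suspend $E$ to a $G_0$-bundle. By Shalom's theorems, $\Lambda$ has a fundamental domain whose return cocycle has square integrable word length. See~\cite[\S2]{Shalom1} for irreducible lattices of higher rank and~\cite[\S3]{Shalom2} for rank one; the property passes to products and to commensurable lattices. The $L^2$ norm of $\log^+\|\beta(\gamma,\cdot)^{\pm1}\|$ is at most a constant times the word length of $\gamma$. Hence the suspended cocycle is square integrable.

Restrict it to a cocompact lattice $\Lambda'<G_0$, which is ergodic by Moore's theorem. The quoted theorem gives a module $(V,\rho)$. Let $G_0$ act on the bundle $\Iso(V,E)$ of linear isomorphisms by $\phi\mapsto g\phi\rho(g)^{-1}$. Haar measure on the compact group gives a $\Lambda'$-invariant probability on this bundle that projects to $m$. Its average over $G_0/\Lambda'$ is $G_0$-invariant. It is therefore the suspension of a $\Lambda$-invariant probability on the bundle $\Iso(V,E)$ over $P$. Let $P'$ be a typical ergodic component of that probability.
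\end{proof}

\section{Formal charts}
Apply Proposition~\ref{prop:frames} to $TM$ over $(M,\mu_1)$. We obtain a module $(V,\rho)$ of dimension $d=\dim M$, an ergodic extension $c:P\to M$, and frames
\[
 \phi_p:V\to T_{c(p)}M,\qquad D\gamma\,\phi_p=\phi_{\gamma p}\,\rho(\gamma).
\]
A \emph{solution of order $N$} is a measurable family of $N$-jets $\psi_p:(V,0)\to(M,c(p))$ with $D_0\psi_p=\phi_p$ and $\gamma\psi_p=\psi_{\gamma p}\rho(\gamma)$.

\begin{lemma}[Solutions of finite order]\label{lem:formal}
A solution of order $N$ extends to a solution of every higher order.
\end{lemma}
\begin{proof}
We first construct some solution of each order $N$. Let $E$ be the pullback to $P$ of the bundle of $N$-jets of functions vanishing at the base point. Its cocycle is bounded for each $\gamma$, because $M$ is compact. Over the extension $P'$ of Proposition~\ref{prop:frames}, the kernel of $E\to T^*M$ is a constant submodule, by Borel density. An invariant complement gives an equivariant splitting $T^*M\to E$. Apply the splitting to $\phi_p^{-1}\in T^*M\otimes V$ and invert the resulting jet. This gives a solution $\psi_{p'}$ over $P'$.

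On almost every ergodic component of the relatively independent joining $P'\times_PP'$, the jet $z=\psi_{p'}^{-1}\psi_{p''}$ is constant, again by Borel density. Both marginals of the component are the measure on $P'$. So composition on the right with $z$ preserves the law of $\psi_{p'}$. The powers of a nontrivial jet tangent to the identity tend to infinity, and recurrence therefore gives $z=\id$. Thus the solution descends to $P$.

Two solutions of order $N$ differ on the right by a constant $G_0$-equivariant polynomial. Composing a solution of higher order with that polynomial gives the required extension.
\end{proof}

\section{Convergence}
Let $X$ be the suspension of $P$. Let $Z$ be uniformly distributed in the unit ball of $\fp$, for a $K_0$-invariant inner product.

\begin{lemma}[One averaging law for all modules]\label{lem:step}
For all large $t$ the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
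\item The operator $\cA f(x)=\mathbb E f(e^{tZ}x)$ has norm at most $1/32$ on the $K_0$-invariant functions of mean zero in $L^2(X)$.
\item Let $W$ be any module without nonzero fixed vectors, with any admissible norm. Then $\mathbb P(|e^{tZ}w|\ge4|w|)\ge3/8$ for all $w\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{lem:decay} and dominated convergence. For (b), the compact form $U$ with Lie algebra $\fk_0\oplus i\fp$ acts unitarily on $W\otimes\mathbb C$ without fixed vectors. So $|uw-w|\ge|w|$ for some $u\in U$. The space $i\fp$ generates the Lie algebra of $U$. Hence there is an integer $q$, independent of $W$, such that each $u\in U$ is a product of $q$ elements $e^{iZ}$ with $|Z|\le1$. It follows that $|Zw|\ge|w|/q$ for some $|Z|\le1$.

The seminorm $Z\mapsto|Zw|$ therefore dominates a linear form of norm at least $|w|/q$. So $|Zw|\ge c'|w|$ with probability at least $3/4$, where $c'>0$ depends only on $G_0$. Since $Z$ acts by a symmetric operator,
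\[
 |e^{tZ}w|^2+|e^{-tZ}w|^2\ge4t^2|Zw|^2 .
\]
The symmetry $Z\mapsto-Z$ now gives (b).
\end{proof}

Fix such a $t$, and call the elements $e^{tZ}$ with $|Z|\le1$ \emph{steps}. The inverse of a step is a step, and $\cA$ is self-adjoint. A \emph{core} is a $K_0$-invariant measurable set $E\subset X$ with $\cA\mathbf 1_E\ge7/8$ on $E$.

\begin{lemma}[Cores]\label{lem:core}
To every $K_0$-invariant set $B$ with $m(B)\le1/32$ one can assign a core $E(B)\subset X\setminus B$ of measure at least $15/16$, in such a way that $E(B)$ decreases as $B$ increases.
\end{lemma}
\begin{proof}
Put $B_0=B$ and $B_{j+1}=B\cup\{\cA\mathbf 1_{B_j}>1/8\}$. These sets increase. If $m(B_j)\le1/16$, then Chebyshev's inequality gives $m(B_{j+1})\le m(B)+16^2\,32^{-2}m(B_j)\le1/16$. Let $E(B)$ be the complement of their union.
\end{proof}

\begin{lemma}[The linear estimate]\label{lem:linear}
Let $E$ be a core and $W$ a module with an admissible norm. Let $\xi:X\to W$ be measurable and $K_0$-equivariant. Suppose that $|g^{-1}\xi(gx)-\xi(x)|\le1$ whenever $g$ is a step and $x,gx\in E$. Then $\int_E|\xi-w|^2\,dm\le2$ for some $w\in W^{G_0}$.
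\end{lemma}
\begin{proof}
We treat $W^{G_0}$ and its orthogonal complement separately.

Suppose that $W$ is trivial. Let $f$ be bounded and $K_0$-invariant, with mean zero and with $f=0$ outside $E$. Then
\[
 \mathbb E\int \mathbf 1_E(x)\mathbf 1_E(e^{tZ}x)\,|f(e^{tZ}x)-f(x)|^2\,dm
 =2\int_E f^2\,\cA\mathbf 1_E\,dm-2\langle\cA f,f\rangle\ge\|f\|_2^2 .
\]
Apply this to the truncated coordinates of $\xi$, minus their means on $E$. Summing and removing the truncation gives $\int_E|\xi-w|^2\le1$, where $w$ is the mean of $\xi$ on $E$.

Suppose that $W^{G_0}=0$, and put $D_s=\{x\in E:|\xi(x)|>s\}$ for $s\ge1$. The hypothesis for $g^{-1}$ gives $|\xi(gx)|\ge|g\xi(x)|-1$ when $x,gx\in E$. By Lemma~\ref{lem:step}(b), $\cA\mathbf 1_{D_{3s}}\ge3/8-1/8$ on $D_s$. If $m(D_{3s})\le1/8$, Chebyshev's inequality gives $m(D_s)\le m(D_{3s})/16$. Since $D_{3s}\subset D_s$, this forces $m(D_s)=0$. Descending from a large power of $3$, we obtain $m(D_1)=0$.
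\end{proof}

\begin{theorem}[Linearizing germs]\label{thm:germs}
There is a measurable family of analytic germs $\psi_p:(V,0)\to(M,c(p))$ with $D_0\psi_p=\phi_p$ and $\gamma\psi_p=\psi_{\gamma p}\rho(\gamma)$ for all $\gamma\in\Lambda$ and almost every $p$.
\end{theorem}
\begin{proof}
\textbf{Norms and coordinates.}
Give $V$ an admissible norm. For a formal series $f=\sum f_n$ with values in $V$ or $\operatorname{End}V$, let $|f_n|$ be the Hilbert--Schmidt norm of the symmetric tensor $f_n$, and put $\|f\|_r=\sum|f_n|r^n$. The norms $|f_n|$ are admissible for the action $g\cdot f=\rho(g)f\rho(g)^{-1}$. The norm $\|\cdot\|_r$ is submultiplicative, and
\[
 \|Df\|_r=\sum n|f_n|r^{n-1},\qquad \|f\circ h\|_r\le\|f\|_{\|h\|_r}\quad\text{if }h(0)=0 .
\]
A series converges near $0$ exactly when one of these norms is finite.

Since $\Lambda$ is torsion-free, it has a fundamental domain $\Omega\subset G_0$ with $K_0\Omega=\Omega$. Using an analytic Riemannian metric on $M$, put $\Phi_x=\exp_{c(p)}\circ\,\phi_p\rho(\omega)^{-1}$ for $x=[\omega,p]$, $\omega\in\Omega$. If $g\omega=\omega'\gamma$ with $\omega'\in\Omega$, put
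\[
 S_{g,x}=\rho(g)^{-1}\,\Phi_{gx}^{-1}\,\gamma\,\Phi_x .
\]
This germ is tangent to the identity. Given a solution of order $N$, let $h_x$ be the Taylor polynomial of degree $N$ of $\Phi_x^{-1}\psi_p\rho(\omega)^{-1}$. It is $K_0$-equivariant in $x$, and
\begin{equation}\label{eq:order}
 S_{g,x}\circ h_x=g^{-1}\cdot h_{gx}\qquad\text{modulo degrees }>N .
\end{equation}

Let $B'$ be a $K_0$-invariant set of measure at most $1/100$ outside which $\omega$ and $\phi_p^{\pm1}$ are bounded. If $g$ is a step and $x,gx\notin B'$, then $\gamma$ lies in a fixed finite set. So there is $R_1>0$ with $\|DS_{g,x}-I\|_{R_1}\le1/8$ for all such $g$ and $x$.

\step{Doubling the order.}
Let $E\subset X\setminus B'$ be a core and let $r\le R_1/(\sqrt d+1)$. Suppose that a solution of order $N$ satisfies $\|Dh_x-I\|_r\le1/4$ on $E$. Extend it to order $2N$ by Lemma~\ref{lem:formal}. The new polynomial has the form $\tilde h_x=h_x+(Dh_x\,\xi_x)_{\le2N}$, where $\xi_x$ has terms of degrees $N<n\le2N$ only. Equivalently, $\tilde h_x=h_x\circ(\id+\xi_x)$ modulo degrees $>2N$.

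Put $k=S_{g,x}\circ h_x$, so that $g^{-1}\cdot h_{gx}=k_{\le N}$. Modulo degrees $>2N$, equation \eqref{eq:order} for $\tilde h$ reads $k+Dk\,\xi_x=k_{\le N}+Dk\,(g^{-1}\cdot\xi_{gx})$. Therefore
\begin{equation}\label{eq:cohomological}
 g^{-1}\cdot\xi_{gx}-\xi_x=\bigl((Dk)^{-1}k_{>N}\bigr)_{\le2N}.
\end{equation}
Let $g$ be a step and $x,gx\in E$. Then $\|h_x\|_r\le R_1$, and the chain rule gives $\|Dk-I\|_r\le1/2$. Thus $\|k_{>N}\|_r\le r/2$, and the right side of \eqref{eq:cohomological} has norm at most $r$.

Apply Lemma~\ref{lem:linear} to the vector $(r^{n-1}\xi_{x,n})_{N<n\le2N}$. Subtracting a constant $G_0$-invariant polynomial from $\xi$ preserves \eqref{eq:cohomological}, and so gives another extension of the solution. For a suitable constant, all the bounds $|\xi_{x,n}|\le Nr^{1-n}$ hold on $E$ outside a $K_0$-invariant set of measure at most $2/N^2$. Where they hold, $\|\tilde h_x-h_x\|_r\le2N^2r$, and hence
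\begin{equation}\label{eq:increment}
 \|D\tilde h_x-Dh_x\|_{r'}\le4N^3e^{-\sqrt N},\qquad r'=re^{-1/\sqrt N}.
\end{equation}

\step{The limit.}
Choose $N_0$ so that $\sum2/N^2\le1/100$ and $\sum4N^3e^{-\sqrt N}\le1/8$, where both sums run over $N=2^jN_0$, $j\ge0$. Start with any solution of order $N_0$. Choose $r\le R_1/(\sqrt d+1)$ so small that $\|Dh_x-I\|_r\le1/8$ outside a set of measure at most $1/100$. Now double the order repeatedly, replacing $r$ by $r'$ each time. At each stage use the core $E(B)$, where $B$ is the union of $B'$ and all earlier exceptional sets. Then $m(B)\le3/100<1/32$, and \eqref{eq:increment} maintains the bound $1/4$.

The radii have a positive limit, and the cores decrease to a set of positive measure. On that set the limiting formal solution converges. Convergence is a $\Lambda$-invariant property of $p$, so it holds almost everywhere.
\end{proof}

\paperpart{Local homogeneity by unipotent joinings}\label{local}
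\noindent\textbf{Outline of Part II.}
From now on we use only the law $\eta$ of the germs $\psi_p$. Lemmas~\ref{lem:K} and~\ref{lem:algebra} describe the changes of source coordinate that preserve $\eta$. Proposition~\ref{prop:leaf} shows that these changes have an orbit of positive measure.

\section{Changes of chart}
Let $\cJ$ be the set of germs of analytic diffeomorphisms $\psi:(V,0)\to M$, and put $c(\psi)=\psi(0)$. We view $\cJ$ inside the Polish space $\cJ^\infty$ of invertible infinite jets. The lattice acts continuously on $\cJ^\infty$ by $\psi\mapsto\gamma\psi\rho(\gamma)^{-1}$. By Theorem~\ref{thm:germs}, $\cJ$ carries an ergodic invariant probability $\eta$ with $c_*\eta=\mu_1$.

Call a set of germs \emph{uniform} if, in a fixed finite atlas, the germs and their inverses extend holomorphically to balls of a common radius with a common bound. On a uniform set, convergence of jets is uniform convergence near $0$. The space $\cJ$ is an increasing countable union of compact uniform sets.

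Write $B_r$ for the ball of radius $r$ in $V$ and $B_r^{\mathbb C}$ for the complex ball. Let $r(\psi)$ be the supremum of the $r\le1$ for which $\psi$ extends to an analytic local diffeomorphism on $B_r$. The sets $\{r>\delta\}$ are $\sigma$-compact. If $u:(V,0)\to V$ is an invertible analytic germ and $|u(0)|<r(\psi)$, then the composition $\psi u$ is an element of $\cJ$. By analytic continuation, the map $\psi\mapsto\psi u$ is injective.

\begin{definition}[Change]\label{def:change}
An invertible analytic germ $u:(V,0)\to V$ is a \emph{$\delta$-change} if $|u(0)|\le\delta$ and $\eta(Eu)=\eta(E)$ for every Borel set $E\subset\{r>\delta\}$.
\end{definition}

\begin{lemma}[Bounds, products and limits]\label{lem:changes}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are $0<\delta_0<R$ such that the $\delta_0$-changes extend holomorphically to $B_{2R}^{\mathbb C}$, with common bounds on $u$ and on $(D_0u)^{-1}$.
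\item Let $u_1,\ldots,u_k$ be $\delta/4$-changes. If each $u_1\cdots u_j$ is a local diffeomorphism of $B_{\delta/2}$ into $B_\delta$, then $u_1\cdots u_k$ is a $\delta$-change.
\item If the jets of a sequence of $\delta$-changes converge to those of an invertible analytic germ $u$, then $\eta(Eu)\ge\eta(E)$ for every Borel set $E\subset\{r>\delta\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) take a uniform set $D$ with $\eta(D)>1/2$, and take $\delta_0$ small relative to its constants. Then $Du$ meets $D$. So $u=\psi^{-1}\psi'$ for two germs in $D$ whose centers are $O(\delta_0)$ apart, which gives the bounds. For (b), note that $r(\psi)>\delta$ implies $r(\psi u_1\cdots u_j)\ge\delta/2$. For (c), the images of $\eta|_{\{r>\delta\}}$ under the changes are at most $\eta$, and they converge weakly to its image under $u$.
\end{proof}

Let $K$ be the group of invertible analytic germs $h:(V,0)\to(V,0)$ for which $\psi\mapsto\psi h$ preserves $\eta$.

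\begin{lemma}[The compact frame group]\label{lem:K}
We may choose $\eta$ so that $K$ is a compact subgroup of $\GL(V)$ centralizing $\rho(G_0)$. On a set of full measure, two germs with the same center differ by an element of $K$. Every ergodic invariant probability $\eta'$ on $\cJ$ with $c_*\eta'=\mu_1$ is the image of $\eta$ under $\psi\mapsto\psi h$, for some germ $h$ fixing $0$.
\end{lemma}
\begin{proof}
The group $K$ is compact by Lemma~\ref{lem:changes}(a),(c) and Montel's theorem. It is normalized by $\rho(\Lambda)$. So each Taylor coefficient of each $h\in K$ has a bounded $\Lambda$-orbit, and is fixed by $G_0$. Bochner's average $B=\int_K(D_0h)^{-1}h\,dh$ is tangent to the identity, commutes with $\rho(G_0)$, and satisfies $BhB^{-1}=D_0h$. Replace $\eta$ by its image under $\psi\mapsto\psi B^{-1}$.

Join $\eta$ and $\eta'$ relatively independently over $M$. Almost every ergodic component has marginals $\eta$ and $\eta'$. On it the germ $h=\psi^{-1}\psi'$ is constant, by Borel density. This proves the last assertion. When $\eta'=\eta$, the constant lies in $K$, which proves the second.
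\end{proof}

Write $e^{t\xi}$ for the local flow of a germ $\xi$ of an analytic vector field at $0\in V$. Let $\fl$ be the set of $\xi$ such that, for every $\delta>0$, the germ $e^{t\xi}$ is a $\delta$-change for all small $|t|$.

\begin{lemma}[The Lie algebra of changes]\label{lem:algebra}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $u_n$ be a $\delta_n$-change, with $\delta_n\to0$. Suppose that $k_n(u_n-\id)\to\xi$ uniformly on a complex ball about $0$, where $k_n\to\infty$. Then $\xi\in\fl$.
\item The set $\fl$ is a finite-dimensional Lie algebra, invariant under $\rho(G_0)$ and $K$. The kernel of $\xi\mapsto\xi(0)$ is $\fk=\operatorname{Lie}K$.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $n$ the map $u_n^{-1}$ sends $B_{2\delta_n}$ into $B_{4\delta_n}$, so it is a $4\delta_n$-change. For small $t$ of either sign, the Euler approximations $u_n^{\lfloor tk_n\rfloor}$ converge to $e^{t\xi}$ near $0$. Fix a small $\delta$. If $|t|$ is small enough, they are eventually $\delta$-changes, by Lemma~\ref{lem:changes}(b). Part (c) of that lemma gives $\eta(Ee^{t\xi})\ge\eta(E)$ for $E\subset\{r>\delta\}$. The same inequality for $-t$ and $\delta/4$, applied to $Ee^{t\xi}$, gives equality. This proves (a).

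Apply (a) to the product and to the commutator of $e^{\xi/n}$ and $e^{\xi'/n}$, with $k_n=n$ and $k_n=n^2$. This shows that $\fl$ is a Lie algebra. It contains $\fk$. Conversely, let $\xi\in\fl$ vanish at $0$, and fix $t$. Composition with $e^{s\xi}$, $|s|\le|t|$, changes $r(\psi)$ by a bounded factor. Dividing $[0,t]$ into short intervals shows that $e^{t\xi}$ is a $\delta$-change for every $\delta$. So $e^{t\xi}\in K$ and $\xi\in\fk$. In particular $\dim\fl<\infty$.

The definition of $\fl$ is invariant under $\rho(\Lambda)$ and $K$. For all large $N$, taking $N$-jets is injective on $\fl$, and the image is a submodule by Borel density. Hence $\fl$ is $\rho(G_0)$-invariant.
\end{proof}

Integrate $\fl$ to a local action $l\mapsto u_l$ of a simply connected Lie group $\tL$ near $0\in V$. The group $G_0$ acts on $\tL$ by automorphisms, with $u_{g(l)}=\rho(g)u_l\rho(g)^{-1}$. The formula $\psi l=\psi u_l$ defines a locally free local right action of $\tL$ on $\cJ$. By Lemma~\ref{lem:changes}(b), for each $\delta$ all $u_l$ with $l$ near $1$ are $\delta$-changes. The orbits of the local action will be called \emph{leaves}. Each is a connected analytic manifold with charts $l\mapsto\psi l$. The groups $\Lambda$ and $K$ permute the leaves, and the identity component of $K$ preserves each of them.

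\section{A leaf of positive measure}

\begin{proposition}[Local homogeneity]\label{prop:leaf}
Some leaf has positive $\eta$-measure.
\end{proposition}
\begin{proof}
Suppose that all leaves are null. Put $V'=\{\xi(0):\xi\in\fl\}$ and choose a submodule $W$ with $V=V'\oplus W$. Let $\pi':V\to V'$ be the projection.

\step{Transverse pairs.}
We claim that every set $\cE\subset\cJ$ of positive measure contains pairs $\psi,\psi'$ such that $c(\psi')=\psi(w)$, where $w\in W\setminus\{0\}$ is arbitrarily small and $|w|<r(\psi)$.

We may assume that $\cE$ is compact, uniform, and contained in the set of full measure of Lemma~\ref{lem:K}. Choose a linear complement $\mathfrak m$ of $\fk$ in $\fl$. As $\xi\to0$, the set $\cE e^\xi$ has the measure of $\cE$ and lies in a shrinking neighborhood of $\cE$. So $\eta(\cE e^\xi\setminus\cE)\to0$. Let $Q$ be a small closed ball about $0$ in $\mathfrak m$. Let $\cE'$ be the set of $\psi\in\cE$ with $\psi e^\xi\in\cE$ for at least nine tenths of the $\xi\in Q$. Then $\eta(\cE')>0$.

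Choose $\psi\in\cE'$ in the support of $\eta|_{\cE'}$. The $K$-translates of its leaf form a null set. So there are $\psi_n\in\cE'$ outside that set with $\psi_n\to\psi$. Consider the equation
\[
 \pi'\bigl((\psi e^{\xi})^{-1}(c(\psi_ne^{\xi'}))\bigr)=0\qquad(\xi\in Q,\ \xi'\in\mathfrak m).
\]
With $\psi$ in place of $\psi_n$ it is solved by $\xi'=\xi$, and its derivative in $\xi'$ is invertible because $Q$ is small. The implicit function theorem gives solutions $\xi'=\theta_n(\xi)$ with $\theta_n\to\id$ in $C^1(Q)$. For large $n$ we can therefore choose $\xi$ so that both $\psi e^\xi$ and $\psi_ne^{\theta_n(\xi)}$ belong to $\cE$. Their displacement $w$ lies in $W$ and tends to $0$. It is nonzero, since otherwise the two germs would differ by an element of $K$. This proves the claim.

\step{The joining.}
Let $X=(G_0\times\cJ^\infty)/\Lambda$, with the suspension $m$ of $\eta$. For $x=[g,\psi]$ with $\psi\in\cJ$, put $\Psi_x(v)=[g,\psi(\rho(g)^{-1}v)]$. This is a chart in a fiber of $(G_0\times M)/\Lambda$, and $\Psi_{gx}=g\Psi_x\rho(g)^{-1}$ for all $g$. Let $\cR$ be the set of triples $(x,y,v)$ such that $x$ and $y$ are analytic, $\Psi_x$ continues as a local diffeomorphism along the segment $[0,v]$, and $\Psi_x(v)=\Psi_y(0)$. This set is $\sigma$-compact and $G_0$-invariant.

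Fix an ergodic unipotent one-parameter subgroup $b^t$. Fix also a compact set $D\subset X$ with $m(D)>3/4$, represented by pairs $(g,\psi)$ with $g$ bounded and $\psi$ in a uniform set. By the theorems of Birkhoff and Egorov, there is a set of positive measure on which the orbit averages of $b^t$ converge uniformly to $m$, both weakly and on $\mathbf 1_D$. Apply the claim in a fiber that meets this set in positive measure. We obtain triples $(x_n,y_n,w_n)\in\cR$ with $x_n,y_n$ in this set and $0\ne w_n\to0$ in $W$.

Let $\epsilon>0$ be so small that $\cR\cap(D\times D\times\overline B_\epsilon)$ is closed. If $b^t$ fixes some $w_n$ with $|w_n|\le\epsilon$, let $J$ be a limit of the orbit averages of that triple. Otherwise let $T_n$ be the first time at which the polynomial $\rho(b^t)w_n$ has norm $\epsilon$. Then $T_n\to\infty$, and we let $J$ be a limit of the averages of the $n$th triple over $[0,T_n]$.

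In both cases $J$ is a $b^t$-invariant probability whose first two marginals are $m$, and $J(\cR)\ge1/2$. Its third marginal is the image of Lebesgue measure on $[0,1]$ under a nonzero polynomial with values in $W\cap\overline B_\epsilon$. Hence $J$ has an ergodic component that is carried by $\cR$, has first two marginals $m$, and satisfies $v\in W$ and $0<|v|\le\epsilon$.

On this component consider the germ $u=\Psi_x^{-1}\Psi_y:(V,0)\to(V,v)$. Its Taylor coefficients, including $v$, are equivariant maps to unipotent representations of the flow. A recurrent vector in such a representation is fixed. So $u$ is constant, and $\Psi_y=\Psi_xu$. By analytic continuation along $[0,v]$, each of $x$ and $y$ determines the other. Thus $x\mapsto y$ is an automorphism of $(X,m)$ that preserves the fibers over $G_0/\Lambda$. In the fiber $[g,\cdot]$ it is composition with $\rho(g)^{-1}u\rho(g)$. For a typical $g$ near $1$, this germ is a $2\epsilon$-change whose value at $0$ lies in $W\setminus\{0\}$.

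\step{A new vector field.}
Letting $\epsilon\to0$, we get $\delta_n$-changes $u_n$ with $\delta_n\to0$ and $u_n(0)\in W\setminus\{0\}$. Composition on the right with $K$ preserves these properties. So we may assume that
\begin{equation}\label{eq:minimal}
 |D_0u_n-I|\le|D_0u_n\,h-I|\qquad(h\in K).
\end{equation}
By Lemma~\ref{lem:changes}(a),(c), every limit of the $u_n$ belongs to $K$. By \eqref{eq:minimal}, $u_n\to\id$ locally uniformly on $B_{2R}^{\mathbb C}$.

Fix $\epsilon'>0$ much smaller than $\delta_0$. Let $k_n$ be the least $k$ for which $u_n^k-\id$ has supremum at least $\epsilon'$ on $B_R^{\mathbb C}$. For finite $k\le k_n$, the average $\bar u_{n,k}=k^{-1}\sum_{0\le j<k}u_n^j$ has derivative within $1/2$ of $I$ on $B_{R/2}^{\mathbb C}$, and
\begin{equation}\label{eq:average}
 k\,(\bar u_{n,k}\circ u_n-\bar u_{n,k})=u_n^k-\id .
\end{equation}
Since $u_n(0)\ne0$, this identity shows that $k_n$ is finite. Clearly $k_n\to\infty$. By Lemma~\ref{lem:changes}(b), $u_n^{k_n}$ is a $\delta_0$-change. Along a subsequence it therefore converges uniformly on $B_R^{\mathbb C}$ to a map $u_*\ne\id$, and $\bar u_{n,k_n}$ converges near $0$ to a map $\bar u$. By \eqref{eq:average},
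\[
 k_n(u_n-\id)\longrightarrow\xi=(D\bar u)^{-1}(u_*-\id)\ne0\qquad\text{on }B_{R/4}^{\mathbb C}.
\]
Lemma~\ref{lem:algebra} gives $\xi\in\fl$. Also $\xi(0)=\lim k_nu_n(0)\in W\cap V'=\{0\}$, so $\xi\in\fk$. But then $h=e^{-\xi/k_n}$ violates \eqref{eq:minimal} for large $n$.
\end{proof}

Let $P_1$ be the union of the leaves of positive measure. By ergodicity there are finitely many, $\Lambda$ permutes them transitively, and $\eta(P_1)=1$. Since $\eta$ is invariant under the local translations, it is a positive smooth measure on $P_1$. The group $K$ acts freely and analytically on $P_1$. The derivative of $c$ at $\psi$ in the direction $\xi\in\fl$ is $D_0\psi(\xi(0))$. By Lemmas~\ref{lem:K} and~\ref{lem:algebra}(b),
\begin{equation}\label{eq:immersion}
 c:P_1/K\to M\ \text{ is an analytic immersion, injective on a set of full measure.}
\end{equation}

\paperpart{Homogeneous realization}\label{global}
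\noindent\textbf{Outline of Part III.}
The local action of $\tL$ on $P_1$ need not be complete, and a small loop in $\tL$ could lift to a path that does not close. Lemma~\ref{lem:escape} bounds the measure of the orbit segments that remain where this can happen. Theorem~\ref{thm:integration} uses the bound to embed $P_1$ in a finite union of homogeneous spaces. We then divide by $K$ and return to $\Gamma$.

\section{Escape from the region of small radius}
If $\fl=0$, then $P_1$ is finite and Theorem~\ref{thm:integration} below is trivial. Assume that $\fl\ne0$, and give it an admissible norm. Let $X$ now be the suspension of $P_1$. It has a measure-preserving local right action of $\tL$ along the fibers, with
\[
 [g,\psi]\,l=[g,\psi\,g^{-1}(l)],\qquad g(xl)=(gx)\,g(l).
\]
A \emph{path} in $\tL$ will mean a finite concatenation of one-parameter segments, starting at $1$. It \emph{lifts} at $x$ if the corresponding flows can be followed in succession from $x$. A loop \emph{closes} at $x$ if it lifts and the lift ends at $x$.

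Fix $\delta_1$ such that $\exp$ is an embedding on the $\delta_1$-ball of $\fl$, and put $O_\delta=\exp\{|\xi|<\delta\}$. Let $\varrho(x)$ be the supremum of the $\delta\le\delta_1$ such that every path in $O_\delta$ lifts at $x$ and every loop in $O_\delta$ closes at $x$. This function is positive and lower semicontinuous, and $\varrho(gx)\ge\varrho(x)/\|g^{-1}\|_{\fl}$. By equivariance, for a path $\sigma$ and any $g\in G_0$,
\begin{equation}\label{eq:closing}
 g(\sigma)\subset O_\delta,\quad\varrho(gx)>\delta
 \quad\Longrightarrow\quad
 \sigma\text{ lifts at }x,\text{ and closes there if it is a loop.}
\end{equation}

Choose a regular $A\in\fa$ with $\alpha_i(A)=1$ for every factor of rank one. Take its components in the other factors so large that $\kappa_i\ge7/4$ in Lemma~\ref{lem:decay}. Put $a^t=\exp(tA)$. Let $G^+$ be the maximal unipotent subgroup expanded by $a^t$, and let $G^{\le0}$ be the opposite minimal parabolic subgroup.

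\begin{lemma}[Rate of escape]\label{lem:escape}
For every sufficiently small $\delta>0$, the sets
\[
 E_T=\{x\in X:\varrho(a^tx)\le\delta\ \text{ for all }0\le t\le T\}
\]
satisfy $m(E_T)\le Ce^{-3T/2}$ for all $T\ge0$.
\end{lemma}
\begin{proof}
Fix compact symmetric neighborhoods $\cO^+\subset G^+$ and $\cO\subset G_0$ of the identity. Define the bounded upper semicontinuous functions
\[
 e_T(x)=\int_{\cO^+}\mathbf 1_{E_T}(ux)\,du,\qquad f_T(x)=\sup_{h\in\cO}e_T(hx).
\]
Until the last paragraph, all constants and compact sets are independent of $T$, $\delta$ and $\tau\ge0$.

We have $E_{T+\tau}\subset a^{-\tau}E_T$. In the integral defining $e_{T+\tau}$, substitute $u\mapsto(a^{-\tau}u'a^\tau)u$ and average over $u'\in\cO^+$. The elements $a^{-\tau}u'a^\tau$ are bounded. Also $e_T(z)\le f_T(h_1z)$ for all $h_1\in\cO$. So for a compact set $\cO_1^+\subset G^+$,
\[
 e_{T+\tau}(y)\le C\int_{\cO_1^+}e_T(a^\tau uy)\,du
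 \le C\int_{\cO_1^+}\int_{\cO}f_T(h_1a^\tau uy)\,dh_1\,du .
\]
For $q\in\cO\cap G^{\le0}$ the elements $a^\tau qa^{-\tau}$ are bounded. Substitute $h_1\mapsto h_1a^\tau qa^{-\tau}$, which replaces $u$ by $qu$ and enlarges the range of $h_1$ by a bounded amount. Average over $q$, and take $y=hx$ with $h\in\cO$. The law of $quh$ has bounded density and bounded support in $G_0$, uniformly in $h$. Hence, for a compact set $\cO_1=K_0\cO_1K_0$,
\[
 f_{T+\tau}(x)\le C\int_{\cO_1}\int_{\cO_1}f_T(h_1a^\tau h_2x)\,dh_1\,dh_2 .
\]
By Lemma~\ref{lem:decay}, the operator on the right has norm at most $Ce^{-7\tau/4}$ on functions of mean zero. The left side vanishes outside $\{\varrho\le C\delta\}$. Therefore
\[
 \|f_{T+\tau}\|_2\le C\bigl(e^{-7\tau/4}+m\{\varrho\le C\delta\}^{1/2}\bigr)\|f_T\|_2 .
\]

Choose $\tau$ large, and then $\delta$ small, so that the factor is at most $e^{-3\tau/2}$. Iterate, and use $m(E_T)\le C\|f_T\|_2$.
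\end{proof}

\section{Integrating the local action}

\begin{theorem}[Integration]\label{thm:integration}
There are finitely many lattices $\Delta_j<\tL$ and an analytic open embedding of $P_1$ in $\widehat Y=\bigsqcup_j\Delta_j\backslash\tL$. It carries the local action to right translation, and it carries $\eta$ to an $\tL$-invariant probability of full support. Moreover, $\fl$ has a basis whose flows on $P_1$ are complete at almost every point.
\end{theorem}
\begin{proof}
Fix $\delta$ as in Lemma~\ref{lem:escape}, with $m\{\varrho>\delta\}>0$. For $l$ near $1$, let $[l]$ be the partially defined map of $X$ obtained by lifting the one-parameter segment from $1$ to $l$. These maps preserve measure. We write them on the right and identify maps that agree almost everywhere.

\step{Two subgroups.}
Let $\fa^\circ$ be the set of elements of $\fa$ with nonzero component in every factor. For $A'\in\fa^\circ$, decompose $\fl=\fl^+\oplus\fl^0\oplus\fl^-$ by the signs of the eigenvalues of $A'$. Let $L^\pm$, $L^0$, $L^{\ge0}$ and $L^{\le0}$ be the corresponding local subgroups. A small path in $L^{\le0}$ remains in $O_\delta$ under $\exp(tA')$ for all $t\ge0$. By Moore's theorem, almost every forward orbit of this flow meets $\{\varrho>\delta\}$. The same holds for $L^{\ge0}$ with time reversed. By \eqref{eq:closing}, if $l$ and $l'$ are small and both lie in $L^{\le0}$, or both lie in $L^{\ge0}$, then
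\begin{equation}\label{eq:parabolic}
 [l]\text{ is defined almost everywhere},\qquad [l][l']=[ll'] .
\end{equation}
Iteration shows that the flow of each eigenvector of $A'$ is complete almost everywhere. Factor each small $l\in\tL$ as $l=l^+l^0l^-$, and put
\[
 F_{A'}(l)=[l^+][l^0][l^-].
\]
This is an automorphism of $(X,m)$. We regard $F_{A'}$ as a germ at $l=1$.

Let $A''$ be close to $A'$, and factor $l^0=k^+k^0k^-$ inside $L^0$ with respect to $A''$. Then the factorization of $l$ for $A''$ is $(l^+k^+)\,k^0\,(k^-l^-)$. By \eqref{eq:parabolic}, $F_{A''}=F_{A'}$. So the germ is constant on each connected component of $\fa^\circ$. Let $F$ be its value on the component containing $A$.

Call $g\in G_0$ a \emph{symmetry} if $g(xF(l))=(gx)F(g(l))$ almost everywhere for each sufficiently small $l$. The symmetries form a group. We show that it contains $G^+$.

\step{Factors of higher rank.}
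Let $\beta$ be a root of a factor with $\dim\fa_i\ge2$. Since $\fa_i\setminus\{0\}$ is connected, the component of $A$ contains some $A'\in\ker\beta$. The root group of $\beta$ commutes with $A'$, so it preserves the three summands used to define $F_{A'}$. It therefore consists of symmetries.

\step{Factors of rank one.}
From now on the decomposition of $\fl$ is that of $A$. Let $Z$ be in the root space of $\alpha_i$, and put $g_s=\exp(sZ)$. Then $g_s$ preserves $\fl^+\oplus\fl^0$, and $a^tg_sa^{-t}=g_{e^ts}$. For small $l$ and $0\le s\le1$, there is a unique small factorization $l=p\,g_s(n)$ with $p\in L^{\ge0}$ and $n\in L^-$. Put
\[
 F_s(l)=[p]\,[g_s(n)] .
\]
This is the conjugate of $F(g_{-s}(l))$ by $g_s$, and $F_0=F$. We must show that $F_1=F_0$. For two automorphisms write $\dist(S,S')=m\{x:xS\ne xS'\}$. We claim that
\begin{equation}\label{eq:holder}
 \dist(F_\epsilon(l),F_0(l))\le C\epsilon^{3/2}\qquad(0<\epsilon\le1)
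\end{equation}
for all $l$ in a fixed neighborhood of $1$.

For $n\in L^-$ and $0\le s\le1$, factor $n=q\,g_s(n')$ with $q\in L^{\ge0}$ and $n'\in L^-$. Let $\sigma(n,s)$ be the triangular loop with successive sides $q$, $g_s(n')$ and $n^{-1}$. If $n$ lies in the exponential of a sufficiently small ball in $\fl^-$, all these loops lie in $O_\delta$. That ball is mapped into itself by $a^t$ for $t\ge0$. Uniqueness of the small factorization and continuity in $t$ give
\[
 a^t(\sigma(n,\epsilon))=\sigma(a^t(n),e^t\epsilon)\subset O_\delta
 \qquad\text{for }0\le t\le T=\log(1/\epsilon).
\]
By \eqref{eq:closing}, the loop $\sigma(n,\epsilon)$ closes at every point outside $E_T$. Now write $l=pn$ and $n=q\,g_\epsilon(n')$. By \eqref{eq:parabolic},
\[
 F_0(l)=[p]\,[n],\qquad F_\epsilon(l)=[p]\,[q]\,[g_\epsilon(n')].
\]
These agree at almost every $x$ with $x[p]\notin E_T$. Lemma~\ref{lem:escape} gives \eqref{eq:holder}.

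Conjugation by $g_s$ preserves $\dist$. Applying \eqref{eq:holder} to $g_{-s}(l)$, we get $\dist(F_{s+\epsilon}(l),F_s(l))\le C\epsilon^{3/2}$ for $0\le s\le1-\epsilon$ and all $l$ in a smaller neighborhood. Divide $[0,1]$ into $k$ equal intervals. Then
\[
 \dist(F_1(l),F_0(l))\le Ck\cdot k^{-3/2}\longrightarrow0 .
\]
So $\exp Z$ is a symmetry. The root space of $\alpha_i$ generates that of $2\alpha_i$. Together with the previous step, this shows that $G^+$ consists of symmetries.

\step{The group law.}
By \eqref{eq:parabolic}, $F(ll')=F(l)F(l')$ for small $l\in\tL$ and small $l'\in L^{\le0}$. Applying a symmetry $g\in G^+$, we get the same identity for small $l'\in g(L^{\le0})$. The space $\fl^0\oplus\fl^-$ is invariant under $G^{\le0}$, so the span of its $G^+$-translates is a submodule. The quotient by this submodule has only positive eigenvalues for $A$, and is therefore zero. Thus finitely many of these translates span $\fl$. Choose a basis from them and write a small $l'$ in coordinates of the second kind. We obtain $F(ll')=F(l)F(l')$ for all small $l$ and $l'$.

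On each compact set, $F(l)$ agrees with the local action once $l$ is small. So $F$ is continuous in measure. Since $\tL$ is simply connected, $F$ extends to a continuous action of $\tL$ on the measure algebra of $X$. This action preserves the projection to $G_0/\Lambda$.

\step{The embedding.}
Here we argue as in~\cite[\S III.4]{RW}. By Mackey's theorem~\cite{Mackey}, the action on the measure algebra comes from a measure-preserving Borel action of $\tL$ on a standard space $X'$, through an isomorphism $\iota:X\to X'$ modulo null sets. The conditional measures over $G_0/\Lambda$ are almost all $\tL$-invariant. By Fubini's theorem we can fix a fiber $[g,P_1]$ with the following properties. Its conditional measure is invariant, $\iota$ is injective on a subset of full measure, and the flows of an eigenbasis of $A$ are complete almost everywhere. Moreover, for almost every $x$ in the fiber, $\iota(xl)=\iota(x)l$ for almost all $l$ in a neighborhood of $1$ whose size is locally uniform in $x$.

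For such an $x$, injectivity of $\iota$ shows that the stabilizer of $\iota(x)$ is discrete. The orbit of $\iota(x)$ has positive finite invariant measure, so the stabilizer is a lattice. The maps $xl\mapsto\iota(x)l$ are analytic local diffeomorphisms, and their domains cover the fiber. They agree almost everywhere with $\iota$, and hence they agree with each other on overlaps. They define a local diffeomorphism into a union of orbits, which is finite because $P_1$ has finitely many components. A local diffeomorphism that is injective outside a null set is injective. Finally, twist the action by the automorphism $g$ of $\tL$ to pass from $[g,P_1]$ to $P_1$.
\end{proof}

\section{From leaves to an affine action}
Regard $P_1$ as an open subset of full measure in $\widehat Y$.

\begin{lemma}[Extension of normalizers]\label{lem:extension}
Let $T$ be an $\eta$-preserving diffeomorphism of $P_1$, and suppose that $T(\psi l)=T(\psi)\alpha(l)$ locally, for some $\alpha\in\operatorname{Aut}(\tL)$. Then $T$ extends uniquely to a diffeomorphism of $\widehat Y$ with $T(yl)=T(y)\alpha(l)$ for all $y$ and $l$.
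\end{lemma}
\begin{proof}
The identity holds along every trajectory contained in $P_1$. By the last assertion of Theorem~\ref{thm:integration}, it holds for almost every $y$ when $l$ belongs to one of a generating family of one-parameter subgroups. It therefore holds for almost every $y$ for each $l\in\tL$. In each component of $\widehat Y$ choose a point $o\in P_1$ at which it holds for almost every $l$. The formula $ol\mapsto T(o)\alpha(l)$ is then well defined. It agrees with $T$ almost everywhere, hence on all of $P_1$. The extension of $T^{-1}$ is its inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Lifts.}
Let $\Gamma_1$ be the stabilizer of $\mu_1$ in $\Gamma$. For $t\in\Gamma_1$, the map $\psi\mapsto t\psi\rho(g_t)^{-1}$ normalizes the action of $\Lambda$ on $\cJ$. It sends $\eta$ to an ergodic invariant probability over $\mu_1$. By Lemma~\ref{lem:K}, there is a germ $B_t$ fixing $0$ such that
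\[
 T_t\psi=t\psi B_t^{-1}
\]
preserves $\eta$. We have $T_t(\psi u)=(T_t\psi)B_tuB_t^{-1}$, and $T_t$ changes $r(\psi)$ by a bounded factor. So $B_t$ normalizes $K$ and $\fl$, and $T_t$ preserves $P_1$. By Lemma~\ref{lem:extension}, the maps $T_t$ and the elements of $K$ extend to $\widehat Y$.

The map $T_tT_sT_{ts}^{-1}$ preserves $\eta$ and is composition on the right with a germ, so it belongs to $K$. Thus $\Gamma_1$ acts on $\widehat Y/K$, preserving the open subset $P_1/K$. This subset lies in the smooth locus, because $K$ acts freely on $P_1$. Put
\[
 Y=\Gamma\times_{\Gamma_1}(\widehat Y/K),\qquad
 Y^\circ=\Gamma\times_{\Gamma_1}(P_1/K),\qquad i[t,y]=t\,c(y),
\]
and let $\nu$ be the probability induced by $\eta$. Then $\nu(Y^\circ)=1$ and $i_*\nu=\mu$. By \eqref{eq:immersion}, $i$ is an equivariant analytic immersion. It is injective on a set of full measure, since distinct translates of $\mu_1$ are mutually singular.

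\step{The double quotient.}
The group $\Gamma$ permutes the finitely many components of $Y$ transitively. Fix a component $\widehat C$ of $\widehat Y$, and let $H$ be its stabilizer in $K$. Then $C=\widehat C/H$ is a component of $Y$, and $Y=\Gamma\times_{\Gamma_C}C$, where $\Gamma_C$ is the stabilizer of $C$.

Let $L$ be the quotient of $\tL\rtimes H$ by the kernel of its action on $\widehat C$. The identity component of $H$ acts through the subalgebra $\fk\subset\fl$, so $\dim L=\dim\widehat C$. The action of $L$ is transitive and preserves a finite measure. Hence $\widehat C=\Delta\backslash L$ for a lattice $\Delta$, we have $C=\Delta\backslash L/H$, and $\nu$ restricts to a multiple of $m_C$. For $t\in\Gamma_C$, compose $T_t$ with an element of $K$ so that it preserves $\widehat C$. It then normalizes $L$ through an automorphism $\alpha$ with $\alpha(H)=H$. If it sends $\Delta$ to $\Delta b$, it is the map $\Delta g\mapsto\Delta b\,\alpha(g)$, and $b\,\alpha(\Delta)b^{-1}=\Delta$. So $(Y,\nu)$ is a homogeneous model.

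\step{Absolutely continuous measures.}
If $\mu$ is absolutely continuous, then $i(Y^\circ)$ has positive volume, so $\dim Y^\circ=\dim M$. The immersion is then a local diffeomorphism. It is injective outside a null set, and hence injective. Its image is open and has full measure, so it is dense in the support of $\mu$.
\end{proof}

\paperpart{Lattices without property (T)}\label{sharp}
\section{An action with no homogeneous model}

\begin{proof}[Proof of Theorem~\ref{converse}]
\textbf{The action.}
Since $\Gamma$ lacks property~(T), the group $G$ has a quotient $G_1$ that is the identity component of the isometry group of a real or complex hyperbolic space. There are a torsion-free cocompact lattice $\Lambda_1<G_1$ and a surjective homomorphism $\chi:\Lambda_1\to\Z$. This is classical for the hyperbolic plane, and is due to Millson~\cite{Millson} and Kazhdan~\cite{Kazhdan} in general. Let $f$ be a hyperbolic automorphism of $\mathbb T^2$ with eigenvalues $\lambda^{\pm1}$, $\lambda>1$. Let $\gamma\in\Lambda_1$ act on $\mathbb T^2$ by $f^{\chi(\gamma)}$, and put
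\[
 M=(G_1\times\mathbb T^2)/\Lambda_1 .
\]
The group $G_1$ preserves an ergodic analytic volume $\mu$ on this compact manifold. By Moore's theorem, every subgroup of finite index in $\Gamma$ acts ergodically. Its image in $G_1$ is unbounded.

For a linear map $S$ between inner product spaces, let $j(S)$ be the logarithm of its norm on the full exterior algebra. This is the sum of the positive logarithms of its singular values. Give $M$ a Riemannian metric.

\step{A property of homogeneous models.}
Suppose that $Y$ and $i$ exist. Then $i$ is a local diffeomorphism, and it sends $m_C$ to $\mu$ because $\Gamma_C$ is ergodic. An $L$-invariant Riemannian metric on $L/H$ descends to an open subset of full measure in $C$. In this metric the derivative of an affine map has the same singular values at every point. Comparing with the metric on $M$, we get constants $c_\gamma$ and a finite measurable function $\varphi$ such that
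\[
 |j(D_x\gamma)-c_\gamma|\le\varphi(x)+\varphi(\gamma x)\qquad(\gamma\in\Gamma_C)
\]
almost everywhere. So the laws of $j(D_x\gamma)-c_\gamma$ under $\mu$ form a tight family.

\step{Failure of tightness.}
The bundle $TM$ is the invariant direct sum of the tangent bundle of the $G_1$-orbits and the two eigenlines of $f$. Let $\beta(g,\omega)\in\Lambda_1$ be the return cocycle of a relatively compact fundamental domain. For $x$ over $\omega\in G_1/\Lambda_1$,
\[
 j(D_xg)=j(\operatorname{Ad}g)+|\chi(\beta(g,\omega))|\log\lambda+O(1).
\]
Let $t$ be the distance by which $g$ moves the base point of the hyperbolic space. Represent $\chi$ by a closed one-form on the compact locally symmetric manifold of $\Lambda_1$. By the Cartan decomposition, $\chi(\beta(g,\cdot))$ is, up to sign and a bounded error, the integral of this form over a Liouville-random geodesic segment of length $t$.

As a function on the unit tangent bundle, the form has mean zero. It is not a coboundary for the geodesic flow, because it has a nonzero period. By the central limit theorem for geodesic flows in negative curvature~\cite{RatnerCLT}, $\chi(\beta(g,\cdot))/\sqrt t$ converges in law to a nondegenerate Gaussian as $t\to\infty$. Take $\gamma\in\Gamma_C$ tending to infinity in $G_1$. Then the laws of $j(D_x\gamma)-c_\gamma$ are not tight for any choice of constants. This is a contradiction.
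\end{proof}

\end{document}
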